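\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cV{\mathcal{V}}
\def\cE{\mathcal{E}}
\def\cB{\mathcal{B}}
\def\bu{\mathbf{u}}
\def\eps{\varepsilon}
\def\osc{\operatorname{osc}}

\begin{document}

\title[Optimal H\"older loss for interval exchange maps]{The interval exchange maps whose cohomological equation has optimal loss of H\"older regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all interval exchange maps without connection for which, up to finitely many obstructions, a datum of class $C^r$ is the coboundary of a function of class $C^s$ whenever $s<r-1$. The necessary and sufficient condition is a form of Lyapunov regularity, and it reduces to Roth's condition for rotations. It holds in almost every direction on every translation surface. It fails for some maps of restricted Roth type.
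\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Regular interval exchange maps}

An \emph{interval exchange map} (i.e.m.) $T$ cuts an interval into $d\ge2$ pieces and rearranges them by translations. Such maps are the return maps of linear flows on translation surfaces, and $d=2$ gives the rotations of the circle. We study the cohomological equation
$$\psi\circ T-\psi=\varphi .$$

For rotations, the loss of regularity in this equation characterizes a Diophantine class. The rotation number is of Roth type exactly when, for all $r>s+1>1$, every $C^r$ datum with zero mean has a $C^s$ solution. In higher genus further obstructions appear, as Forni discovered \cite{For1}. Marmi, Moussa and Yoccoz \cite{MMY1,MMY2} defined i.e.m.\ of Roth type and of restricted Roth type, and obtained continuous solutions after a finite-dimensional correction. Marmi and Yoccoz \cite{MY} then proved that, for restricted Roth type and $r>1$, these solutions are H\"older continuous with some small exponent.

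We extend the statement for rotations, in both directions, to all i.e.m.\ with no connection. The full result is Theorem \ref{main}; a short version follows.

\begin{theorem}\label{intro1}
For an i.e.m.\ $T$ with no connection, the following are equivalent.
\begin{enumerate}
\item For all $r>s+1>1$, the piecewise $C^r$ functions that are coboundaries of $C^s$ functions form a subspace of finite codimension.
\item $T$ is regular (Definition \ref{defreg}).
\end{enumerate}
In that case every piecewise $C^r$ function, $r>1$, can be written as $\chi+\psi\circ T-\psi$, where $\chi$ is piecewise polynomial of degree $<r$ and $\psi$ is of class $C^s$ for every $s<r-1$.
\end{theorem}

No unique ergodicity, spectral gap or hyperbolicity is assumed. If $T$ satisfies the growth condition (a) of \cite{MMY1}, regularity means that the upper Lyapunov exponents of the Kontsevich--Zorich cocycle add up to zero. The conclusion also holds for data with only $r$ derivatives in $L^1$. No i.e.m.\ allows $s>r-1$ (Proposition \ref{sharp}). We do not treat the endpoint $s=r-1$.

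\begin{theorem}\label{intro2}
\begin{enumerate}
\item Almost every i.e.m.\ is regular.
\item On every translation surface, for almost every direction, the return map to a transversal in good position is regular.
\item There is an i.e.m.\ of restricted Roth type, with $d=4$, which is not regular.
\end{enumerate}
\end{theorem}

By part (3), the loss $1+\eps$ is false under the hypothesis of \cite{MY}. We also count the obstructions. This gives, for almost every $T$ of genus $g\ge2$, the best exponent in the theorem of Marmi and Yoccoz: it is $\min(r-1,\lambda_g,1-\lambda_2)$, where the $\lambda_i$ are the Kontsevich--Zorich exponents (Corollary \ref{best}).

In the Sobolev scale, Forni \cite{For3} proved a loss of $3+\eps$ derivatives in almost every direction on every surface, and of $1+\eps$ for almost every surface with respect to a measure with nonzero exponents. Forni, Marmi and Matheus \cite{FMM} allowed zero exponents and slightly worse Diophantine behaviour, with data in $C^{k+BV}$ and solutions in $C^{k-1}$. Marmi, Ulcigrai and Yoccoz \cite{MUY} extended \cite{MY} to maps of absolute restricted Roth type, and applied this to individual surfaces through the work of Chaika and Eskin \cite{CE}. The self-similar case was studied by Faure, Gou\"ezel and Lanneau \cite{FGL}; Forni \cite{For4} notes that a H\"older loss of $1+\eps$ should follow from their work in that case. The closest result is that of Fr\k{a}czek and Kim \cite{FK}. Under a full measure condition, they find the exact H\"older regularity of the solution in terms of invariant distributions, for data that are piecewise $C^{n+1}$ with power or logarithmic singularities at the endpoints. All these papers give sufficient conditions on $T$. We know of no earlier necessary and sufficient condition in higher genus.

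Our proof of sufficiency follows the scheme of \cite{MMY1}: we correct the derivative first and then the function. As in \cite{FK}, the corrections use the whole Lyapunov filtration. We replace the Rauzy--Veech algorithm by a variant of the Rauzy graphs, akin to the train track splitting sequences of \cite{Ag}, which sees all singularities at once. Lemma \ref{dual} is a discrete relative of Bufetov's finitely additive measures \cite{Bu}. The main new argument is the proof of necessity.

\subsection{Summary of the contents}

Section 2 recalls the definitions and attaches to each scale $\ell$ a finite graph and a norm on piecewise constant functions. In section 3 we define regularity and state the main theorem (sections 3.1--3.3), prove sufficiency (sections 3.4--3.6), and prove necessity (sections 3.7--3.10). Section 4 compares regularity with the Roth type conditions and proves Theorem \ref{intro2}.

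\section{Background on interval exchange maps}

\subsection{Interval exchange maps and function spaces}

Let $T$ be an irreducible i.e.m.\ of $I=(0,1)$, with intervals of continuity $I_\alpha$, $\alpha\in\mathcal A$. Their endpoints are $0=u_0<\dots<u_d=1$. We call $u_1,\dots,u_{d-1}$ the \emph{singularities}, and we denote those of $T^{-1}$ by $v_1,\dots,v_{d-1}$. We always assume that $T$ has \emph{no connection}, that is, $T^mv_j\neq u_i$ for $m\geq0$. Then every infinite half-orbit is dense \cite{Ke}. Sets and functions are considered up to countable sets, and
$$\delta\psi:=\psi\circ T-\psi .$$

Let $C^s=C^s([0,1])$ and $C^r(\bu)=\prod_\alpha C^r(\overline{I_\alpha})$, and let $\Gamma\simeq\R^{\mathcal A}$ be the space of functions constant on each $I_\alpha$. Derivatives $D$ of data are taken piecewise. The space of coboundaries is
$$F_{r,s}:=C^r(\bu)\cap\delta C^s .$$

For $r=m+\rho$, with $m\ge1$ an integer and $0<\rho\le1$, let $\cB^r$ be the Banach space of functions $\varphi$ that belong to $W^{m,1}$ on each $I_\alpha$ and satisfy
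$$\int_{I_\alpha\cap(I_\alpha-h)}|D^m\varphi(x+h)-D^m\varphi(x)|\,dx=O(h^\rho).$$
It contains $C^r(\bu)$ and the piecewise Sobolev spaces $W^{r,p}$. The space $\cB^2$ is the space of data used in \cite{MMY1}.

Let $g$ be the genus of a suspension of $T$, and $\Sigma$ its set of $d-2g+1$ marked points. The \emph{boundary operator} $\partial:C^0(\bu)\to\R^\Sigma$ is onto and vanishes on $\delta C^0$. Its coordinates are signed sums of one-sided limits at the $u_i$. Its kernel $\Gamma_\partial$ in $\Gamma$ is identified with the first absolute (co)homology of the surface \cite[\S2.6]{MY}.

\subsection{The Kontsevich--Zorich cocycle}\label{ssKZ}

The Rauzy--Veech algorithm induces $T$ on a decreasing sequence of intervals $I(n)$. The induced maps exchange $d$ intervals $I_\alpha(n)$, and the towers over these partition $I$. The Birkhoff sum of $\chi\in\Gamma$ along the tower over $I_\alpha(n)$ is $(B(0,n)\chi)_\alpha$, where $B(m,n)\in SL(d,\Z)$ is the Kontsevich--Zorich cocycle. Put $q_n=\|B(0,n)\|$, the largest height of a tower, so that $q_n\le q_{n+1}\le2q_n$.

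Let $n_0=0$, and let $n_{k+1}$ be the first integer for which $B(n_k,n_{k+1})$ is positive. Let $\Gamma_s$ be the space of those $\chi$ with $\|B(0,n)\chi\|=O(q_n^{-\sigma})$ for some $\sigma>0$. It is isotropic in the symplectic space $\Gamma_\partial$. The map $T$ is of \emph{restricted Roth type} \cite[\S3.1]{MY} if:
\begin{itemize}
\item[(a)] $\|B(n_k,n_{k+1})\|=O(q_{n_k}^\eps)$ for all $\eps>0$;
\item[(b)] the norm of $B(0,n)$ on functions of zero mean is $O(q_n^{1-\theta})$ for some $\theta>0$;
\item[(c)] for $m\le n$, the restriction of $B(m,n)$ to $B(0,m)\Gamma_s$ and the inverse of the induced quotient map have norm $O(q_n^\eps)$ for all $\eps>0$;
\item[(d)] $\dim\Gamma_s=g$.
\end{itemize}
Given (d), the first half of (c) implies the second \cite[\S3.2]{MY}. Under (a), all lengths $|I_\alpha(n)|$ are $q_n^{-1+o(1)}$ \cite[\S3.5]{MY}. All heights are then $q_n^{1+o(1)}$, because they are at least $q_{n_k}$ when $n\ge n_{k+1}$.

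\subsection{The graph at scale $\ell$}

Put $\ell_k=2^{-k}$. Fix $k_0\geq 2$ such that distinct points among the $u_i,v_j$ are more than $\ell_{k_0}$ apart, and let $0<\ell\le\ell_{k_0}$.

Follow the forward orbit of each $v_j$ until it first comes at distance $<\ell$ from a singularity. The point reached is a \emph{tip}. The earlier points, for all $j$, form a finite set $V_\ell$, which increases as $\ell$ decreases. The components of $I\setminus V_\ell$ are the \emph{cells}. The components of $I\setminus(V_\ell\cup\{u_1,\dots,u_{d-1}\})$ are the \emph{edges}. Let $w(\ell)$ be the largest length of an edge. It tends to $0$ with $\ell$.

The images of the edges under $T$ are the components of the complement of $V_\ell$ and the tips. So each edge $e$ leads from a cell $o(e)\supset e$ to a cell $t(e)\supset Te$. This defines an oriented graph $G_\ell$ with $d-1$ more edges than vertices.

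Let $J$ be the union of the cells that contain a singularity. It contains all the tips. Every other cell is both an edge and the image of an edge. The edges in $J$, fewer than $2d$ in number, are the \emph{bases}. The first return map $T_J$ to $J$ is a translation on each base. The iterates of a base before its return are edges, and form a \emph{column}. As $T$ has no periodic point, the columns partition $I$. We call the first and last edges of a column \emph{exceptional}. There are fewer than $4d$ exceptional edges, and all other edges satisfy $o(e)=e$ and $t(e)=Te$.

\begin{lemma}\label{cyl}
\begin{enumerate}
\item Every edge has length at least $\ell$.
\item Suppose $w=w(\ell)\ge8d\ell$. Then there are an interval $K$ with $|K|\ge w/2$ and an integer $1\le n\le2/w$ such that $K,\dots,T^{n-1}K$ lie in distinct edges and $T^n$ acts on $K$ as a translation by some $\eta$ with $0<|\eta|\le d\ell$.
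\end{enumerate}
\end{lemma}

\begin{proof}
A base has a singularity as an endpoint, so its length is at least $\ell$. This gives (1).

Let $e$ be an edge longer than $2\ell$. A tip in $e$ lies within $\ell$ of an endpoint of $e$. Hence there is an edge $e'$ such that $Te'$ contains $e$ shortened by $\ell$ at each end, and contains all of $e$ if $e$ has no tip. Start from an edge $e_0$ of length $w$, put $e_{j+1}=e_j'$, and stop at the first repetition $e_{a+n}=e_a$. At most $d-1$ of these edges contain a tip, so all of them have length at least $w-2d\ell$. Let $K'$ be $e_a$ shortened by $d\ell$ at each end. Then $T^{-j}K'\subset e_{a+j}$ for $0\le j\le n$, and we take $K=T^{-n}K'$.
\end{proof}

\subsection{Norms on piecewise constant functions}

Let $\cV_\ell$ and $\cE_\ell$ be the spaces of functions constant on cells and on edges, respectively. Then $\delta\cV_\ell\subset\cE_\ell$. For a bounded function $f$ put
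$$|f|_\ell=\sum_e\sup_e|f| .$$
From Lemma \ref{cyl}(1) we get
\begin{equation}\label{comp}
|f|_{\ell'}\le\frac{w(\ell)}{\ell'}\,|f|_\ell\quad(\ell'\le\ell),\qquad
\ell\,|f|_\ell\le\|f\|_{L^1}\le w(\ell)\,|f|_\ell\quad(f\in\cE_\ell).
\end{equation}

\begin{lemma}\label{jump}
\begin{enumerate}
\item Let $\varphi\in C^0(\bu)$, and let $\psi$ be uniformly continuous on each cell. Then every jump of $\psi$ is at most $2|\varphi-\delta\psi|_\ell$.
\item The graph $G_\ell$ is connected and $\cE_\ell=\Gamma\oplus\delta\cV_\ell$. The same splitting holds for integer-valued functions.
\end{enumerate}
\end{lemma}

\begin{proof}
At $x\in V_\ell$, the jump of $\delta\psi$ equals the jump of $\psi$ at $Tx$ minus its jump at $x$. Neither $\varphi$ on $V_\ell$ nor $\psi$ at the tips has a jump. Summing along the orbit of $x$ up to the tip gives (1).

By (1), if $\psi\in\cV_\ell$ and $\delta\psi\in\Gamma$, then $\psi$ is constant. So $G_\ell$ is connected and the sum is direct. Given $f\in\cE_\ell$, choose the jumps of $\psi\in\cV_\ell$ one after another, going backwards from the tips, so that $f-\delta\psi$ has no jump on $V_\ell$. Then $f-\delta\psi\in\Gamma$.
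\end{proof}

We write $[f]$ for the component of $f\in\cE_\ell$ in $\Gamma$. It does not change when $\ell$ decreases. For $\chi\in\Gamma$ define
$$\|\chi\|_\ell=\min_{\psi\in\cV_\ell}|\chi-\delta\psi|_\ell .$$

Fix a spanning tree of $G_\ell$. Each $\chi$ is congruent modulo $\delta\cV_\ell$ to a unique function vanishing on the tree. Its values on the $d$ remaining edges form a vector $A_\ell\chi$, and $A_\ell\in GL(d,\Z)$ by Lemma \ref{jump}. Each coordinate of $A_\ell\chi$ is the signed sum of $\chi$ along a simple cycle, and such sums vanish on $\delta\cV_\ell$. Therefore
\begin{equation}\label{Al}
\|A_\ell\chi\|_\infty\le\|\chi\|_\ell\le d\,\|A_\ell\chi\|_\infty .
\end{equation}

\begin{lemma}\label{aver}
Let $\theta$ be a measurable function with oscillation at most $a$ on each cell. Then
$$\|[f]\|_\ell\le|f-\delta\theta|_\ell+8da\quad(f\in\cE_\ell),\qquad
\osc\theta\le|\delta\theta|_\ell+(8d+2)a .$$
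\end{lemma}

\begin{proof}
Let $\bar\theta\in\cV_\ell$ be the average of $\theta$ on cells. The average of $\delta\theta$ on an edge equals $\delta\bar\theta$ if the edge is not exceptional, and differs from it by at most $2a$ otherwise. So $|f-\delta\bar\theta|_\ell\le|f-\delta\theta|_\ell+8da$, which gives the first inequality. For the second, take $f=0$ and note that $\osc\bar\theta\le|\delta\bar\theta|_\ell$, since $G_\ell$ is connected.
\end{proof}

\subsection{Duality}

For a linear form $\xi$ on $\Gamma$, put $\xi_\beta=\xi(1_{I_\beta})$ and define $\Omega\xi\in\Gamma$ by
$$(\Omega\xi)_\alpha=\sum_{TI_\beta<TI_\alpha}\xi_\beta-\sum_{I_\beta<I_\alpha}\xi_\beta ,$$
where $<$ means ``to the left of''. This is the usual intersection matrix. Put $\xi(e)=\xi([1_e])$, and let $\|\xi\|^*_\ell=\max_e|\xi(e)|$, the maximum being over the edges of $G_\ell$.

\begin{lemma}\label{dual}
We have $\|\Omega\xi\|_\ell\le8d^2\|\xi\|_\ell^*$. If $\Omega\xi=0$ and $\|\xi\|^*_\ell\to0$ as $\ell\to0$, then $\xi=0$.
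\end{lemma}

\begin{proof}
For each cell $K$ we have $[\delta1_K]=0$, so $\sum_{o(e)=K}\xi(e)=\sum_{t(e)=K}\xi(e)$. We may therefore define $\psi\in\cV_\ell$ by
$$\psi(K)=\sum_{e'<K}\xi(e')=\sum_{Te'<K}\xi(e').$$
Since $\xi_\beta=\sum_{e'\subset I_\beta}\xi(e')$, the value of $\Omega\xi$ on an edge $e$ is $\sum_{Te'<Te}\xi(e')-\sum_{e'<e}\xi(e')$. This equals $\delta\psi(e)$ if $e$ is not exceptional, and differs from it by at most $2d\|\xi\|^*_\ell$ otherwise. The inequality follows.

If $\Omega\xi=0$, then $\osc\psi\le|\delta\psi|_\ell\le8d^2\|\xi\|^*_\ell$. Each $\xi_\beta$ is within $2d\|\xi\|_\ell^*$ of a difference of two values of $\psi$. Now let $\ell\to0$.
\end{proof}

\section{The cohomological equation}

\subsection{Regular interval exchange maps}

For quantities depending on $\ell$, we write $a\preceq b$ if for every $\eps>0$ there is $C_\eps$ such that $a\le C_\eps\ell^{-\eps}b$. The index $k$ stands for the scale $\ell_k$, $k\ge k_0$. The \emph{exponent} of $\chi\in\Gamma$ is
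$$\lambda(\chi)=\limsup_{\ell\to0}\frac{\log\|\chi\|_\ell}{\log(1/\ell)} .$$
It is at most $1$ by (\ref{comp}), and $\lambda(\chi+\chi')\le\max(\lambda(\chi),\lambda(\chi'))$. Hence every subspace $E\subset\Gamma$ has a \emph{normal basis} $(\omega_i)$, in which $\lambda(\sum c_i\omega_i)=\max_{c_i\ne0}\lambda(\omega_i)$. The numbers $\lambda(\omega_i)$ are the \emph{exponents of $E$}. Their sum is the minimum over all bases of $E$ of the corresponding sum (see \cite{BP}). We denote the exponents of $\Gamma$ by $\lambda_1\ge\dots\ge\lambda_d$.

\begin{definition}\label{defreg}
An i.e.m.\ with no connection is \emph{regular} if
\begin{itemize}
\item[(R1)] $w(\ell)\preceq\ell$;
\item[(R2)] $\lambda_1+\dots+\lambda_d=0$.
\end{itemize}
\end{definition}

Condition (R2) is Lyapunov's classical notion of regularity for the matrices $A_\ell$.

\subsection{Some consequences of the two conditions}

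\begin{lemma}\label{shadow}
Let $E\subset\Gamma$ be a rational subspace. The sum of its exponents is nonnegative. Suppose that it is zero. Let $\tau\in\R$, and let $(\chi_k)$ be a sequence in $\Gamma$ with
$$\chi_{k+1}-\chi_k\in E,\qquad\|\chi_{k+1}-\chi_k\|_{k+1}\preceq\ell_k^{-\tau}.$$
Then there is $\chi\in\chi_{k_0}+E$, depending linearly on the sequence, such that $\|\chi_k-\chi\|_k\preceq\ell_k^{-\tau}$.
\end{lemma}

\begin{proof}
Let $(\omega_i)$ be a normal basis of $E$, with exponents $\tau_i$ and dual basis $(\xi_i)$. The multivector $\bigwedge_iA_\ell\omega_i$ is a fixed nonzero multiple of a nonzero integral multivector, so its norm is bounded below. By (\ref{Al}), $\sum\tau_i\ge0$.

Suppose $\sum\tau_i=0$. Replacing $\omega_i$ by $y\in E$ in the wedge product gives
$$|\xi_i(y)|\le C\|y\|_\ell\prod_{j\ne i}\|\omega_j\|_\ell\preceq\ell^{\tau_i}\|y\|_\ell .$$
So $y_k=\chi_{k+1}-\chi_k$ satisfies $|\xi_i(y_k)|\preceq\ell_k^{\tau_i-\tau}$. Define $\chi=\chi_{k_0}+\sum_{\tau_i>\tau}\sum_j\xi_i(y_j)\omega_i$. Then
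$$\chi_k-\chi=\sum_{\tau_i\le\tau}\sum_{j<k}\xi_i(y_j)\omega_i-\sum_{\tau_i>\tau}\sum_{j\ge k}\xi_i(y_j)\omega_i .$$
The coefficient of $\omega_i$ is $\preceq\ell_k^{\tau_i-\tau}$, and $\|\omega_i\|_k\preceq\ell_k^{-\tau_i}$.
\end{proof}

\begin{lemma}\label{cob}
Let $\chi\in\Gamma$ and $\psi\in C^s$, with $0<s\le1$.
\begin{enumerate}
\item If $\delta\psi$ is piecewise affine with slope $\chi$, then $\lambda(\chi)\le1-s$.
\item If $\delta\psi=\chi$ and (R1) holds, then $\lambda(\chi)\le-s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an interval $K$, let $\mu(K)$ be the increment of $\psi$ on $K$ divided by $|K|$. It is $O(\ell^{s-1})$ if $|K|\ge\ell$. In case (1), $\chi$ equals $\mu(Te)-\mu(e)$ on an edge $e$. Regard $\mu$ as an element of $\cV_\ell$. Then $\chi-\delta\mu$ vanishes outside the exceptional edges and is $O(\ell^{s-1})$ on them. Part (2) is Lemma \ref{aver} with $\theta=\psi$.
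\end{proof}

\begin{remark}
For a rotation by $\alpha$, a denominator $q$ of the continued fraction and a scale $\ell=2\|q\alpha\|$, the set $V_\ell$ has fewer than $q$ points. So (R1) implies Roth's condition. The converse is contained in Proposition \ref{RV}. Moreover (R2) follows from (R1), because $\lambda(\delta x)\le-1$ and $\lambda_1\le1$.
\end{remark}

\begin{proposition}\label{abs}
If (R1) holds and the exponents of $\Gamma_\partial$ add up to zero, then $T$ is regular.
\end{proposition}

\begin{proof}
Write $\chi=f+\delta\psi$ with $\psi\in\cV_\ell$ and $|f|_\ell=\|\chi\|_\ell$. The function $\psi$ is continuous at the $u_i$. By Lemma \ref{jump}, its jumps at the $v_j$ are at most $2\|\chi\|_\ell$. Since $\partial$ involves only one-sided limits and vanishes on $\delta C^0$, we get $\|\partial\chi\|\le C\|\chi\|_\ell$. So the integer matrices $\partial A_\ell^{-1}$ range over a finite set.

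Hence, for $b\in\partial\Gamma$, there are $\chi_k\in\Gamma$ with $\partial\chi_k=b$ and $\|\chi_k\|_k$ bounded. By (R1) and (\ref{comp}), Lemma \ref{shadow} applies with $E=\Gamma_\partial$ and $\tau=0$. It gives $\chi$ with $\partial\chi=b$ and $\lambda(\chi)\le0$. So a normal basis of $\Gamma_\partial$ extends to a basis of $\Gamma$ whose exponents have sum at most $0$.
\end{proof}

\subsection{Optimal H\"older regularity of the solutions}

\begin{theorem}\label{main}
For an i.e.m.\ $T$ with no connection, the following are equivalent.
\begin{enumerate}
\item $T$ is regular.
\item For every $r>1$ there are linear operators $L_0,L_1$ on $\cB^r$ such that
$$\varphi=L_1\varphi+\delta L_0\varphi\qquad(\varphi\in\cB^r).$$
The operator $L_1$ is bounded into the piecewise polynomials of degree $<r$, and $L_0$ is bounded into $C^s$ for every $0\le s<r-1$.
\item $F_{r,s}$ has finite codimension in $C^r(\bu)$ whenever $r>s+1>1$.
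\item $F_{r,s}$ has finite codimension in $C^r(\bu)$ whenever $2>r>s+1>1$.
\end{enumerate}
\end{theorem}

The implications $(2)\Rightarrow(3)\Rightarrow(4)$ are clear. We prove $(1)\Rightarrow(2)$ in sections 3.4--3.6, and $(4)\Rightarrow(1)$ in sections 3.7--3.10.

\subsection{Approximate solutions}

Assume that $T$ is regular. The constants below are uniform when $\varphi$ stays in a bounded set.

\begin{lemma}\label{step1}
Let $\varphi\in\cB^{1+\rho}$, with $0<\rho\le1$. There are $\chi_1\in\Gamma$ and $\mu_k\in\cV_k$, depending linearly on $\varphi$, such that $\|D\varphi-\chi_1-\delta\mu_k\|_{L^1}\preceq\ell_k^\rho$.
\end{lemma}

\begin{proof}
Let $f=D\varphi$, and let $f_k\in\cE_k$ be its average on edges. Then
$$\|f-f_k\|_{L^1}\le\frac1{\ell_k}\sum_e\iint_{e\times e}|f(x)-f(y)|\,dx\,dy\le\frac{Cw(\ell_k)^{1+\rho}}{\ell_k}\preceq\ell_k^\rho .$$
By (\ref{comp}), $\|[f_{k+1}]-[f_k]\|_{k+1}\preceq\ell_k^{\rho-1}$. Lemma \ref{shadow} gives $\chi_1$ with $\|[f_k]-\chi_1\|_k\preceq\ell_k^{\rho-1}$. Take $\mu_k$ of zero mean such that $f_k-\chi_1-\delta\mu_k$ vanishes on the spanning tree. Then apply (\ref{Al}) and (\ref{comp}).
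\end{proof}

\begin{lemma}\label{step2}
Let $0<\sigma\le1$, and let $\varphi$ be piecewise in $W^{1,1}$. Let $\mu_k\in\cV_k$ satisfy $\|D\varphi-\delta\mu_k\|_{L^1}\preceq\ell_k^\sigma$. Then there are $\chi_0\in\Gamma$, linear in $(\varphi,(\mu_k))$, and functions $\psi_k$, affine on each cell of $G_k$, such that
\begin{equation}\label{approx}
\sup|D\psi_k|\preceq\ell_k^{\sigma-1},\qquad|\varphi-\chi_0-\delta\psi_k|_k\preceq\ell_k^\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Normalize $\int\mu_k=0$. By (\ref{comp}), $|\delta(\mu_{k+1}-\mu_k)|_{k+1}\preceq\ell_k^{\sigma-1}$. By Lemma \ref{aver}, the same bound holds for $\sup|\mu_{k+1}-\mu_k|$, and hence for $\sup|\mu_k|$.

On each cell, let $\gamma_k$ be the primitive of $\mu_k$ with zero mean. Then $\sup|\gamma_k|\preceq\ell_k^\sigma$. Let $\phi_k\in\cE_k$ be the average of $\varphi-\delta\gamma_k$ on edges, and put $R_k=\varphi-\delta\gamma_k-\phi_k$. On each edge $R_k$ has zero mean and derivative $D\varphi-\delta\mu_k$, so $|R_k|_k\preceq\ell_k^\sigma$. We have
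$$\phi_{k+1}-\phi_k-\delta(\gamma_k-\gamma_{k+1})=R_k-R_{k+1}.$$
Lemma \ref{aver} and (\ref{comp}) then give $\|[\phi_{k+1}]-[\phi_k]\|_{k+1}\preceq\ell_k^\sigma$. By Lemma \ref{shadow}, there are $\chi_0\in\Gamma$ and $\beta_k\in\cV_k$ with $|\phi_k-\chi_0-\delta\beta_k|_k\preceq\ell_k^\sigma$. Take $\psi_k=\gamma_k+\beta_k$.
\end{proof}

\subsection{The H\"older estimate}

\begin{lemma}\label{step3}
Let $\varphi\in C^0(\bu)$ and $\chi_0\in\Gamma$, and let $\psi_k$ be affine on each cell of $G_k$. If (\ref{approx}) holds, then $\varphi-\chi_0=\delta\psi$, where $\psi$ has zero mean and belongs to $C^s$ for all $s<\sigma$.
\end{lemma}

\begin{proof}
Normalize $\int\psi_k=0$. The function $\theta=\psi_{k+1}-\psi_k$ has oscillation $\preceq\ell_k^\sigma$ on each cell of $G_{k+1}$, and $|\delta\theta|_{k+1}\preceq\ell_k^\sigma$. By Lemma \ref{aver}, $\sup|\theta|\preceq\ell_k^\sigma$. So $\psi_k$ converges uniformly to a function $\psi$, with $\sup|\psi-\psi_k|\preceq\ell_k^\sigma$ and $\delta\psi=\varphi-\chi_0$.

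Let $\ell_{k+1}<|x-y|\le\ell_k$. At most two points of $V_k$ lie between $x$ and $y$. By Lemma \ref{jump}, the jumps of $\psi_k$ there are $\preceq\ell_k^\sigma$. Together with the bound on the slope, this gives $|\psi_k(x)-\psi_k(y)|\preceq\ell_k^\sigma$. Hence $|\psi(x)-\psi(y)|\preceq\ell_k^\sigma$.
\end{proof}

Let $\varphi\in\cB^{1+\rho}$. Subtract a piecewise primitive of $\chi_1$, and apply Lemmas \ref{step2} and \ref{step3} with $\sigma=\rho$. This proves statement (2) of Theorem \ref{main} for $1<r\le2$. The function $\psi$ is linear in $\varphi$, because $\delta$ is injective on continuous functions of zero mean.

\subsection{Higher differentiability and the number of obstructions}

Suppose $D\varphi=\chi+\delta\psi$, and let $\Psi$ be a primitive of $\psi$. Then $\varphi-\delta\Psi$ is a piecewise primitive of $\chi$. So statement (2) for $r$ implies statement (2) for $r+1$. This completes the proof of $(1)\Rightarrow(2)$.

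\begin{proposition}\label{codim}
Let $T$ be regular. Let $s=m+\sigma<r-1$, where $m\ge0$ is an integer and $0<\sigma<1$. Suppose that neither $-\sigma$ nor $1-\sigma$ is an exponent. Then
$$\operatorname{codim}F_{r,s}=m(d-1)+\#\{i:\lambda_i>-\sigma\}+\#\{i:\lambda_i>1-\sigma\}.$$
\end{proposition}

\begin{proof}
Let $m=0$. Every class modulo $F_{r,s}$ contains a piecewise affine function $P$. We claim that $P\in\Gamma+F_{r,s}$ if and only if $\lambda(DP)<1-\sigma$, and that $\chi\in\Gamma$ lies in $F_{r,s}$ if and only if $\lambda(\chi)<-\sigma$. These conditions are necessary by Lemma \ref{cob}. They are sufficient by Lemmas \ref{step2} and \ref{step3}, applied with an exponent slightly larger than $\sigma$; in the second case we use only Lemma \ref{step3}, with $\psi_k\in\cV_k$. The formula follows.

For $m\ge1$, differentiation maps $C^r(\bu)/F_{r,s}$ onto $C^{r-1}(\bu)/F_{r-1,s-1}$, with kernel $\Gamma/(\Gamma\cap F_{r,s})$. By minimality, $\Gamma\cap F_{r,s}=\R\,\delta x$. We conclude by induction.
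\end{proof}

\subsection{A priori estimates}

The space $F_{r,s}$ is the image under $\delta$ of the Banach space of zero mean functions $\psi\in C^s$ with $\delta\psi\in C^r(\bu)$. If $F_{r,s}$ has finite codimension, it is therefore closed. The open mapping theorem then gives, for all such $\psi$,
\begin{equation}\label{apriori}
\|\psi\|_{C^s}\le C\|\delta\psi\|_{C^r}.
\end{equation}

\begin{proposition}\label{sharp}
For any $T$ with no connection and any $r,s\ge0$ with $s>r-1$, the space $F_{r,s}$ has infinite codimension.
\end{proposition}

\begin{proof}
Take a column of $G_\ell$ of measure at least $1/2d$. Let $a\le w(\ell)$ be its width and $n\ge1/(2da)$ its height. Let $\phi$ be a fixed smooth bump of zero mean, rescaled to the base. Put $\psi=\sum_{j<n}\min(j,n-j)\,\phi\circ T^{-j}$. Then $\|\psi\|_{C^s}\ge C^{-1}na^{-s}$ and $\|\delta\psi\|_{C^r}\le Ca^{-r}$. This contradicts (\ref{apriori}) as $\ell\to0$.
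\end{proof}

\emph{From here to the end of section 3 we assume statement (4) of Theorem \ref{main}.}

\begin{lemma}\label{mean}
There is $s_0<1$ with the following property. Let $s_0\le s<\rho<1$ and $s\le s'<1$. Then, for every smooth function $\mu$ on $[0,1]$ and every interval $K$,
$$\frac1{|K|}\Big|\int_K\mu\Big|\le C\big(|K|^{s-1}\|\delta\mu\|_{C^\rho}+|K|^{s'-1}\|\mu\|_{L^1}\big).$$
\end{lemma}

\begin{proof}
The spaces $X_s=\{\psi\in C^s:\delta\psi\in\Gamma,\ \int\psi=0\}$ have dimension at most $d$ and decrease with $s$. So they coincide for $s$ in some interval $[s_0,1)$, with $s_0>0$.

Let $\psi$ be the primitive of $\mu$ with zero mean, and put $r=1+\rho$. Write $\delta\psi=\Phi+\chi$, with $\chi\in\Gamma$ and $\|\Phi\|_{C^r}\le C\|\delta\mu\|_{C^\rho}$. In the finite-dimensional normed space $C^r(\bu)/F_{r,s}$, the class of $\chi$ equals that of $-\Phi$. So $\chi$ is within $C\|\Phi\|_{C^r}$ of $\delta\psi_0$ for some $\psi_0\in X_s$. By (\ref{apriori}),
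$$\|\psi-\psi_0\|_{C^s}\le C\|\delta\mu\|_{C^\rho}.$$
Since $X_s=X_{s'}$ is finite-dimensional,
$$\|\psi_0\|_{C^{s'}}\le C\sup|\psi_0|\le C(\|\mu\|_{L^1}+\|\delta\mu\|_{C^\rho}).$$
The lemma follows by adding the increments of $\psi-\psi_0$ and of $\psi_0$ on $K$.
\end{proof}

\subsection{Almost invariant sets}

The next lemma says that a small set containing an interval cannot be almost invariant. We deduce from it condition (R1) and a bound on the clustering of orbits.

\begin{lemma}\label{iso}
Let $0<c<1$, and let $L$ be small enough. If a measurable set $Z$ contains an interval of length $L$ and $|Z|\le L^c$, then $|Z\triangle TZ|>L^{1+c}$.
\end{lemma}

\begin{proof}
Choose the parameters in the following order:
\begin{itemize}
\item $s_0\le s<\rho<1$ such that $\kappa:=(1+c)(1-\rho)-(1-s)>0$;
\item $0<b<\min(c,\kappa)$;
\item $s'\in(s,1)$ such that $1-s'<b$.
\end{itemize}
Put $\eta=L^{1+c}$ and $N=L^b/\eta$, and suppose that $|Z\triangle TZ|\le\eta$.

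Let $Z'$ be the union of $Z$ and the $2\eta$-neighbourhoods in $I$ of all the $u_i$ and $v_j$. Then $|Z'\triangle TZ'|\le C\eta$. Put
$$t(x)=\min\{|m|:T^mx\in Z'\},\qquad\mu_0=\max(0,1-t/N).$$
We have $|\delta\mu_0|\le1/N$ and $\int\mu_0\le|Z'|+2N|Z'\triangle TZ'|\le CL^b$. Extend $\mu_0$ by $1$ outside $I$. Let $\mu$ be its convolution with a standard mollifier supported in $[-\eta,\eta]$.

Let $a_\alpha$ be the translation length of $T$ on $I_\alpha$. The function $\mu_0(y+a_\alpha)-\mu_0(y)$ is bounded by $1/N$ on $I_\alpha$. It vanishes at the points outside $I_\alpha$ that are within $\eta$ of it, since both terms equal $1$ there. Therefore
$$\|\delta\mu\|_{C^\rho}\le C\eta^{-\rho}/N=CL^{(1+c)(1-\rho)-b},\qquad\|\mu\|_{L^1}\le CL^b .$$
Also $\mu=1$ on an interval of length $L/2$. Lemma \ref{mean} gives $1\le C(L^{\kappa-b}+L^{s'-1+b})$, which is false for small $L$.
\end{proof}

\begin{lemma}\label{R1}
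Condition (R1) holds.
\end{lemma}

\begin{proof}
Let $0<c<1$, and let $\ell$ be small with $w=w(\ell)\ge8d\ell$. Take $K$ and $n$ from Lemma \ref{cyl}, and a subinterval $K'\subset K$ of length $L=w^{1+c}$. The set $Z=\bigcup_{0\le j<n}T^jK'$ satisfies $|Z|\le2w^c\le L^{c/3}$ and $|Z\triangle TZ|\le2d\ell$. By Lemma \ref{iso}, $w^{(1+c)(1+c/3)}\le2d\ell$. Since $c$ is arbitrary, (R1) follows.
\end{proof}

\begin{lemma}\label{visits}
Let $c,\eps\in(0,1)$, and let $\ell$ be small enough. Consider an orbit segment of length at most $\ell^{c-1}$ that stays at distance at least $\ell^2$ from $u_0,\dots,u_d$. It has at most $\ell^{-\eps}$ points in any interval of length $2\ell$.
\end{lemma}

\begin{proof}
Call a column of $G_\ell$ \emph{short} if its height is at most $\ell^{c-1}$. By (R1), the short columns have total measure at most $\ell^{c/2}$. So the union $H$ of the bases of the other columns is not empty.

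Let $x$ be the first point of the segment. One of the intervals $(x-\ell^2,x)$ and $(x,x+\ell^2)$ lies in an edge; call it $K$. Along the segment the images of $K$ avoid the singularities, so they also lie in edges, and they describe a path in $G_\ell$. An interval of length $2\ell$ meets the closures of at most four edges. If the lemma fails, the path therefore uses some edge more than $\ell^{-\eps}/4$ times. Every closed path passes through a base. So the path runs through at least $M=\lfloor\ell^{-\eps}/5\rfloor$ consecutive complete columns, and these are short. Hence there is an interval $K_1\subset J$ of length $\ell^2$ such that $K_1,T_JK_1,\dots,T_J^{M-1}K_1$ avoid $H$.

Now induce $T_J$ on $H$. Cut the bases in $H$ at the first backward iterate in $H$ of each singularity. This decomposes $J$ into at most $3d$ towers for $T_J$, in which each floor is an interval inside a single base. The towers that meet $K_1$ have height greater than $M$.

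Put $\Lambda=M^{1/(3d+1)}$. By the pigeonhole principle, there is $M_*\in\{1,\Lambda,\dots,\Lambda^{3d}\}$ such that no tower has height in $[M_*,\Lambda M_*)$. Call a tower \emph{tall} if its height is at least $\Lambda M_*$. Let $\eta$ be the largest width of a tall tower, and let $X$ be the union of the tall towers without their bottom floors. Then $K_1\subset X\subset J\setminus H$, and
$$|X|\ge\max(\ell^2,\eta\Lambda M_*/2).$$
The set $X$ is obtained from the bases of the short columns by removing at most $3dM_*$ floors. So it is a union of at most $5dM_*$ intervals, each inside a base. The length $L$ of the longest one satisfies
$$\ell^4\le L\le w(\ell),\qquad L\ge\frac{\eta\Lambda}{10d}.$$

Let $Z$ be the part of the columns of $G_\ell$ that lies over $X$. It is contained in the short columns, so $|Z|\le\ell^{c/2}\le L^{c/8}$. Since $\Lambda\ge\ell^{-\eps/4d}\geq L^{-\eps/16d}$, we also have
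$$|Z\triangle TZ|=|X\triangle T_JX|\le6d\eta\le60d^2L/\Lambda\le L^{1+\eps/17d}.$$
This contradicts Lemma \ref{iso}.
\end{proof}

\subsection{Spreading a function along orbits}

Our hypothesis concerns H\"older data, while the norms $\|\cdot\|_\ell$ are built from indicator functions of edges. The next lemma passes from one to the other.

\begin{lemma}\label{spread}
Let $0<\rho<1$, $1\le p<\infty$ and $0<c<(1-\rho)/3$. For every short enough interval $K\subset I$, we can write
$$1_K=h+\delta\mu,\qquad\mu\in L^p,\qquad\|h\|_{C^\rho}\le C|K|^{1-\rho-3c}.$$
\end{lemma}

\begin{proof}
An \emph{atom of size $\ell$} is a $C^1$ function $f$ on $[0,1]$, supported in an interval of length $2\ell$, with $|f|\le1$ and $|Df|\le1/\ell$. Fix $\eps>0$ with $2\eps+3\eps/c\le c/2p$.

Let $f$ be an atom of small size $\ell$. Put $\ell'=\ell^{1+c}$ and $N=\lfloor\ell^{c-1}\rfloor$. Choose a $C^1$ function $0\le\zeta\le1$ with $|D\zeta|\le3/\ell'$, equal to $0$ within $\ell'/2$ of $\{u_0,\dots,u_d\}$, and equal to $1$ at distance at least $\ell'$ from this set. The operator $Pf=(\zeta f)\circ T^{-1}$ preserves $C^1([0,1])$, and
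$$P^jf(x)=f(T^{-j}x)\prod_{i=1}^j\zeta(T^{-i}x).$$
Once the backward orbit of $x$ has come at distance $<\ell'/2$ from some $u_i$, these terms and their derivatives vanish. Lemma \ref{visits} applies to the part of the orbit before that time. It bounds the number of visits to the supports of $f$ and of $D\zeta$, and gives
$$\sum_{j\le N}|P^jf|\le C\ell^{-\eps},\qquad\sum_{j\le N}|DP^jf|\le C\ell^{-2\eps}/\ell' .$$

Iterating the identity $f=Pf+(1-\zeta)f+\delta Pf$, we get
$$f=P^jf+(1-\zeta)\sum_{i<j}P^if+\delta\sum_{i=1}^jP^if .$$
Average this over $0\le j<N$ to obtain $f=h+f'+\delta\mu$. Then
$$\|h\|_{C^\rho}\le C\ell^{-2\eps}\ell'^{-\rho}/N\le C\ell^{1-\rho-2c-2\eps}.$$
Also $|\mu|\le C\ell^{-\eps}$ and $\|\mu\|_{L^1}\le2N\ell\le2\ell^c$, so $\|\mu\|_{L^p}\le C\ell^{c/p-\eps}$. Finally, $f'$ is a linear combination of $d+1$ atoms of size $\ell'$. The absolute values of its coefficients add up to at most $C\ell^{-2\eps}\le\ell^{-3\eps}$.

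Repeat the construction on these new atoms. After $n$ steps the atoms have size $a_n=\ell^{(1+c)^n}$, and their total coefficient is at most $(a_0\cdots a_{n-1})^{-3\eps}\le a_n^{-3\eps/c}$. Their combination tends to $0$ in $L^1$. By the choice of $\eps$, the next step contributes at most $Ca_n^{1-\rho-3c}$ to $\|h\|_{C^\rho}$ and at most $Ca_n^{c/2p}$ to $\|\mu\|_{L^p}$. Summing over $n$, we obtain
$$f=h+\delta\mu,\qquad\|h\|_{C^\rho}\le C\ell^{1-\rho-3c},\qquad\|\mu\|_{L^p}\le C\ell^{c/2p}.$$

By a Whitney partition of unity, $1_K$ is the sum over $j\ge0$ of bounded multiples of two atoms of size $2^{-j}|K|$. Summing the last estimates over $j$ proves the lemma.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

It remains to prove (R2). Let $(\omega_i)$ be a normal basis of $\Gamma$ with $\lambda(\omega_i)=\lambda_i$, and let $(\xi_i)$ be the dual basis. We claim that
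\begin{equation}\label{xi}
\|\xi_i\|^*_\ell\preceq\ell^{\lambda_i}\qquad\text{whenever }\lambda_i>0 .
\end{equation}

Take $1-\lambda_i<s<\rho<1$. The space $W=D(F_{1+\rho,s})$ has finite codimension in $C^\rho(\bu)$. It is the range of a bounded operator, so it is closed. By Lemma \ref{cob}(1), every element of $\Gamma\cap W$ has exponent at most $1-s<\lambda_i$, so $\xi_i$ vanishes on $\Gamma\cap W$. Hence $\xi_i$ extends to a continuous linear form on $C^\rho(\bu)$ that vanishes on $W$.

Let $e$ be an edge of $G_\ell$, and apply Lemma \ref{spread} with $p=1/(1-s)$. Since $1_e-[1_e]\in\delta\cV_\ell$, we get $[1_e]-h=\delta\mu$ with $\mu\in L^p$. A primitive $\psi$ of $\mu$ belongs to $C^s$, and $D\delta\psi=[1_e]-h\in C^\rho(\bu)$. So $[1_e]-h\in W$, and
$$|\xi_i(e)|=|\xi_i(h)|\le Cw(\ell)^{1-\rho-3c}.$$
Now use (R1), and let $\rho\to1-\lambda_i$ and $c\to0$. This proves (\ref{xi}).

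Let $m$ be the number of positive exponents. By (\ref{xi}) and Lemma \ref{dual}, the vectors $\Omega\xi_1,\dots,\Omega\xi_m$ are linearly independent, and $\lambda(\Omega\xi_i)\le-\lambda_i$. Therefore $\lambda_{d+1-i}\le-\lambda_i$ for $1\le i\le m$. The remaining $d-2m$ exponents are nonpositive, so $\sum\lambda_i\le0$. Lemma \ref{shadow} gives the reverse inequality. Theorem \ref{main} is proved. \qed

\section{Regularity and the Roth type conditions}

\subsection{Comparison with the Kontsevich--Zorich cocycle}

\begin{proposition}\label{RV}
If $T$ satisfies condition (a), then (R1) holds, and for every $\chi\in\Gamma$
$$\lambda(\chi)=\limsup_{n\to\infty}\frac{\log\|B(0,n)\chi\|}{\log q_n}.$$
\end{proposition}

\begin{proof}
Suppose $w=w(\ell)\ge8d\ell$, and take $K$ and $\eta$ from Lemma \ref{cyl}. Let $n$ be the first step at which all Rauzy--Veech towers have height $>2/w$ and width $<w/4$. By section \ref{ssKZ}, their widths are then $w^{1+o(1)}$. The interval $K$ contains a floor, and this floor cannot meet itself again within time $2/w$. So $w^{1+o(1)}\le|\eta|\le d\ell$, which gives (R1).

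Now let $1/2\le\ell q_n\le1$. Write $\chi=f+\delta\psi$ with $\psi\in\cV_\ell$ and $|f|_\ell=\|\chi\|_\ell$. For $x\in I_\alpha(n)$ with return time $N$,
$$(B(0,n)\chi)_\alpha=\sum_{j<N}f(T^jx)+\psi(T^Nx)-\psi(x).$$
The points $T^jx$ are $\ell^{1+o(1)}$-separated, so each edge contains $\preceq1$ of them. Since $|I(n)|\preceq\ell$, there are $\preceq1$ points of $V_\ell$ between $x$ and $T^Nx$. By Lemma \ref{jump}, $\|B(0,n)\chi\|\preceq\|\chi\|_\ell$. Thus $\|B(0,n)A_\ell^{-1}\|\preceq1$. This matrix has determinant $\pm1$, so its inverse satisfies the same bound. We conclude by (\ref{Al}).
\end{proof}

Almost every $T$ satisfies (a) \cite{MMY1}. Apply Oseledets' theorem to Zorich's acceleration of the cocycle \cite{Zo}, whose matrices have determinant $1$. It shows that the exponents in Proposition \ref{RV} almost surely add up to zero. This proves Theorem \ref{intro2}(1). The $\lambda_i$ are then the normalized Kontsevich--Zorich exponents. They are symmetric about $0$, exactly $g$ of them are positive \cite{For2}, and $\lambda_2<\lambda_1=1$ \cite{Ve}.

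\begin{corollary}\label{best}
Let $g\ge2$. For almost every $T$ and every $r>1$, the supremum of the exponents $s$ for which the solution operator of \cite[\S3.4]{MY} takes its values in $C^s$ is
$$s_*=\min(r-1,\ \lambda_g,\ 1-\lambda_2).$$
\end{corollary}

\begin{proof}
By \cite[\S3.3]{MY}, the space $F_{r,0}$ is the kernel of a correction operator of rank $g$ defined on $\ker\partial$. So it has codimension $(d-2g+1)+g=d-g+1$. The solution operator takes its values in $C^s$ exactly when $F_{r,s}=F_{r,0}$. For $0<s<s_*$, Proposition \ref{codim} gives $\operatorname{codim}F_{r,s}=(d-g)+1$, so equality holds. For $s>s_*$, the codimension is larger, by Proposition \ref{codim} or \ref{sharp}.
\end{proof}

\subsection{Almost every direction on every translation surface}

Let $S$ be a translation surface, rotated so that the chosen direction is vertical, and let $g_t$ be the Teichm\"uller flow. A horizontal segment is in \emph{good position} if each endpoint is a marked point, or is joined to one by a vertical segment that does not meet the given segment. In the absence of vertical connections, the return map $T$ to such a segment has no connection, and $\Gamma_\partial\simeq H^1(S,\R)$ (see \cite{MUY}). Consider a closed curve made of first return orbits and of pieces of the segment. The period of $\chi\in\Gamma_\partial$ on it is the signed sum of the values of $\chi$ on these orbits.

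Put $N_t(\chi)=\sup_\gamma|\chi(\gamma)|/\operatorname{length}_{g_tS}(\gamma)$, where $\gamma$ runs over closed curves. On compact subsets of the stratum, $N_t$ is comparable to any continuous norm on the Hodge bundle. Chaika and Eskin \cite[Theorems 1.1 and 1.2]{CE} proved that the Birkhoff and Oseledets theorems hold in almost every direction on $S$. In such a direction:
\begin{itemize}
\item the geodesic visits some compact set with positive frequency, hence at times $t_n\to\infty$ with $t_{n+1}/t_n\to1$;
\item $H^1(S,\R)$ has a basis $(\chi_i)$ with $t_n^{-1}\log N_{t_n}(\chi_i)\to\theta_i$ and $\sum\theta_i=0$.
\end{itemize}
Lengths change by a factor at most $e^{|t|}$ under $g_t$. So $N_t(\chi_i)=e^{(\theta_i+o(1))t}$ for all $t$, and every essential closed curve on $g_tS$ has length at least $e^{-o(t)}$.

Suppose $w=w(\ell)\ge8d\ell$. Lemma \ref{cyl} gives an essential closed curve of horizontal length $O(\ell)$ and vertical length $O(1/w)$. At the time $t=\frac12\log(1/w\ell)\le\log(1/\ell)$, its length is $O(\sqrt{\ell/w})$. Hence (R1) holds.

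A simple cycle of $G_\ell$ is realized by a closed curve, made of the return orbits of the midpoints of its edges and of horizontal segments in the cells of $J$. Its vertical length is $O(1/\ell)$ and its horizontal length is $O(w(\ell))$. At the time $t=\log(1/\ell)$, its length is therefore $\preceq1$. By (\ref{Al}), $\|\chi_i\|_\ell\preceq N_t(\chi_i)$, so $\lambda(\chi_i)\le\theta_i$. By Lemma \ref{shadow}, the exponents of $\Gamma_\partial$ add up to zero. Proposition \ref{abs} now proves Theorem \ref{intro2}(2).

\subsection{A map of restricted Roth type which is not regular}

We use loops in the Rauzy diagram of $\binom{A\,B\,C\,D}{D\,C\,B\,A}$ of the kind considered in \cite[Appendix A]{MMY1}. For $n\ge1$, let $\gamma_n$ be the loop whose successive winners are
$$D,\ D,\ C,\ D,\ A,\ A,\ B\ (n\text{ times}),\ A .$$
Each step adds the coordinate of the winner to that of the loser. So the matrix of $\gamma_n$ is
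$$M_n=\begin{pmatrix}1&n&0&n+1\\1&n+1&0&n+2\\1&0&2&2\\1&0&1&2\end{pmatrix}.$$
In the coordinates $p=(\chi_D,\chi_B-\chi_A)$ and $q=(\chi_C,\chi_A-\chi_C+\chi_D)$, it acts by
$$p'=p+\begin{pmatrix}2&1\\1&1\end{pmatrix}q,\qquad q'=q+\begin{pmatrix}1&0\\0&n\end{pmatrix}p' .$$
Its eigenvalues are therefore $\theta_1^{\pm1}$ and $\theta_2^{\pm1}$, where $y=\theta+\theta^{-1}-2$ solves $y^2-(n+2)y+n=0$. This gives $\theta_1>n$ and $1<\theta_2<3$. So the ratio $\kappa_n=\log\theta_2/\log\theta_1$ is positive and tends to $0$. Fix $N$ with $\kappa_N\ne\kappa_1$.

Choose integers $k_j$ with $k_{j+1}/(k_1+\dots+k_j)\to\infty$. Every letter wins infinitely often in the path $\gamma_1^{k_1}\gamma_N^{k_2}\gamma_1^{k_3}\gamma_N^{k_4}\cdots$. So this is the Rauzy--Veech path of some $T$ with no connection \cite{MMY1}.

\emph{The map $T$ is of restricted Roth type.} Any product of two of the matrices $M_1,M_N$ is positive, which gives (a). For $\chi$ of zero mean, the ratios $(B(0,n)\chi)_\alpha/(B(0,n)1)_\alpha$ have zero weighted mean. Their oscillation decays exponentially in $n$, by Birkhoff's contraction of the Hilbert metric. Since $q_n\le2^n$, this gives (b).

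For (c) and (d) we use a monotone quadratic form, as in \cite{Wo}. By the formulas above, $Q=p\cdot q$ satisfies
$$Q(M_n\chi)\ge Q(\chi)+c\|\chi\|^2\qquad(n=1,N)$$
for some $c>0$. Pull back the plane $\{p=0\}$ from the end of the $m$-th loop, and let $E$ be a limit of these planes as $m\to\infty$. For $\chi\in E$, the images $\chi^{(m)}$ at the ends of the loops all satisfy $Q\le0$. Hence $-Q(\chi^{(m)})$ is comparable to $\|\chi^{(m)}\|^2$, and it decreases by a definite factor at each loop. So $E$ is uniformly contracted. As $\Gamma_s$ is isotropic, $\Gamma_s=E$. This gives (d) and the first half of (c), and hence all of (c).

\emph{The map $T$ is not regular.} If it were, Proposition \ref{RV} and $\det B(0,n)=1$ would give
$$\frac{\log\|\bigwedge^2B(0,n)\|}{\log q_n}\longrightarrow\lambda_1+\lambda_2 .$$
But at the ends of the blocks $\gamma_1^{k_j}$ this ratio tends to $1+\kappa_1$, and at the ends of the blocks $\gamma_N^{k_j}$ it tends to $1+\kappa_N$. This proves Theorem \ref{intro2}(3). By Theorem \ref{main}, for this $T$ there are $1<r<2$ and $0<s<r-1$ such that $F_{r,s}$ has infinite codimension.

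\end{document}
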